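\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\starspace}{\begin{center} * $\qquad$ * $\qquad$ * \end{center}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Nn}{\mathcal N}
\newcommand{\nN}{\overline{\mathcal N}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Murphy's law for Semple / Nash towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Repeated prolongation, or Nash blow-up, desingularizes every curve. It has recently been shown to fail in higher dimension, on toric varieties which reproduce themselves. Here we show that it can fail in every possible way. For each complex affine variety $Y$ we construct a variety which contains $Y\times(\C^*)^4$ as an open set and is itself an open set of its own Nash blow-up. For each normal singularity we construct a variety from which no sequence of Nash blow-ups and normalizations removes it. So the process does not reduce varieties to toroidal, rational or Cohen--Macaulay singularities. We also give a toric variety along whose normalized tower the multiplicity grows exponentially. We close with open problems.
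\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and History.}

Every complex variety $X$ lies at the bottom of a canonical tower
\begin{equation*}
\ldots \to \Nn^k(X)\to \Nn^{k-1}(X)\to \ldots \to \Nn(X)\to X .
\end{equation*}
The Nash blow-up $\Nn(X)$ is the closure of the graph of the Gauss map of $X$. For a curve, $\Nn^k(X)$ is the $k$-th Cartan prolongation, and it sits in level $k$ of the Monster / Semple tower. By Nobile's theorem \cite{Nob} it is smooth for large $k$. This fact is part of the dictionary of Castro and Montgomery \cite{CM} between points of that tower and singular curves. They mention the prolongations of higher rank, which govern varieties of higher dimension, but do not pursue them.

Semple \cite{Sem} and Nash (see \cite{Spi}) asked whether the tower desingularizes every variety. Gonz\'alez-Sprinberg \cite{GS} asked the same of the normalized tower $\nN{}^k(X)$, in which one normalizes after each blow-up. For surfaces the normalized tower succeeds, and the proof has two halves. Hironaka \cite{Hir} showed that it reaches sandwiched singularities, which are rational. Spivakovsky \cite{Spi} showed that it resolves those.

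Castillo, Duarte, Leyton-\'Alvarez and Liendo \cite{CDLL} answered both questions in the negative, with a normal toric fourfold which is an open subset of its own Nash blow-up. Further examples appear in \cite{CDLL3, CDLLc, LPR}. All of these are toric, and all are cycles of finitely many singularities. They leave room for a weaker theorem, like the first half of the proof for surfaces. The tower might still carry every variety to one with toroidal, or at least rational, singularities. Since toric singularities are resolved by combinatorics, this would have saved much of the proposal.

We show that no theorem of this kind holds. {\bf Every singularity occurs, up to a smooth factor, at every level of the tower of some variety} (Theorem \ref{thm:nash}). If the singularity is normal, then this stays true however normalizations are mixed in (Theorem \ref{thm:normal}). The normalized tower may even start from a family of $A_\ell$ surface singularities (Theorem \ref{thm:double}). Following Vakil \cite{Vak}, we call this Murphy's law. We also show that a toric tower can contain infinitely many types of singularity, of unbounded multiplicity (Theorem \ref{thm:growth}).

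Our starting point is the fourfold of \cite{CDLL}. Multiplying it by a singular variety $Y$ does not help, since the tower of a product is the product of the towers, and may resolve the factor $Y$. The new ingredient is an ideal on the fourfold which the self-reproduction carries into its own square, and which differentiation then restores. Arbitrary poles can be attached to this ideal without disturbing the cycle.

\starspace

\paragraph{\em Note.} Our examples have dimension at least five. We do not decide whether the normalized tower resolves threefolds, the case left open by \cite{Spi} and \cite{CDLL}.

\section{Preliminaries. Construction}

Varieties are irreducible and defined over $\C$. A bar denotes normalization. The operations $\Nn$ and $\nN$ depend only on the local analytic structure, and they commute with products by $\C^m$ (see \cite{Nob, CDLL}).

\subsection{Prolonging a ring.}
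Let $R$ be a finitely generated domain, and let $z_1,\ldots,z_n\in R$ be a transcendence basis of its fraction field. The derivations $\partial/\partial z_j$ extend uniquely to that field. The {\em prolongation} of $R$ in the coordinates $z$ is the ring
$$R^1=R\,[\,\partial\varphi/\partial z_j : \varphi\in R,\ 1\le j\le n\,].$$
By Leibniz' rule it is enough to differentiate generators of $R$.

\begin{lem}\label{lem:chart}
$\Spec R^1$ is an open subset of $\Nn(\Spec R)$.
\end{lem}

\paragraph{\bf Proof.} Embed $\Spec R$ in $\C^n\times\C^N$ by the $z_j$ and by generators $\varphi_1,\ldots,\varphi_N$. The $n$-planes which are graphs over $\C^n$ form an affine open cell of the Grassmannian. In this cell the Gauss map is the matrix $(\partial\varphi_i/\partial z_j)$. The closure of its graph has coordinate ring $R^1$. Q.E.D.

\subsection{The toric fourfold.}
Let $a,b,c,d$ be independent variables, and put
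$$p=\frac{cd}{a},\qquad q=\frac{ab^2}{c},\qquad r=\frac{a^2b^3}{c^2d},\qquad \Lambda=\C[a,b,c,d,p,q,r].$$
We shall use the relations
\begin{equation}\label{eq:rel}
ap=cd,\qquad cq=ab^2,\qquad q^2=bdr,\qquad pr=bq .
\end{equation}
The ring $\Lambda$ is that of \cite[\S 2]{CDLL}, where our seven generators are called $h_1$, $h_2$, $h_3$, $h_5$, $h_6$, $h_7$, $h_4$. It is proved there that $\Lambda$ is normal. Write $S$ for the set of Laurent monomials which lie in $\Lambda$.

Define a monomial substitution $\theta$ by
$$\theta(a)=r,\qquad \theta(b)=aq,\qquad \theta(c)=ar,\qquad \theta(d)=dr .$$
It is an automorphism of the group of Laurent monomials. Indeed its image contains $r,a,d,q$, and so contains $b$ and $c$ by (\ref{eq:rel}). (It is the inverse of the matrix $U$ of \cite{CDLL}.) The ideal on which the paper turns is
$$\fa=(q,\ bd,\ dr)\subset\Lambda .$$

We prolong $\Lambda$ in the coordinates $a,b,c,d$. If $\xi$ is a monomial and $e$ is one of these coordinates, then $\partial_e\xi$ is an integer multiple of $\xi/e$. Table \ref{tab} is computed from (\ref{eq:rel}).

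\begin{table}[ht]
\renewcommand\arraystretch{1.25}
$$
\begin{array}{|c|c||c|c|c|c|}
\hline
\xi & \theta(\xi) & \theta(\xi/a) & \theta(\xi/b) & \theta(\xi/c) & \theta(\xi/d)\\
\hline
p & adr & ad & [\,q/b\,] & d & a\\
r & abq & ap & b & p & c\\
\hline
q & aq^2 & abd & q & bd & [\,ab\,]\\
bd & adqr & [\,adq\,] & dr & [\,dq\,] & aq\\
dr & abdqr & abdq & bdr & bdq & [\,abq\,]\\
\hline
\end{array}
$$
\caption{An entry $\theta(\xi/e)$ is bracketed exactly when $\partial_e\xi=0$.}\label{tab}
\end{table}

\begin{lem}\label{lem:seed}
\begin{itemize}
\item[(a)] $\theta(\Lambda^1)=\Lambda$.
\item[(b)] $\theta(\fa)\subset\fa^2$.
\item[(c)] $\theta(\partial_e\fa)\subset\fa$ for $e=a,b,c,d$. Each generator of $\fa$ has the form $\theta(\partial_e\xi)$ with $\xi\in\fa$, up to a nonzero constant.
\end{itemize}
\end{lem}

\paragraph{\bf Proof.} (a) The ring $\theta(\Lambda^1)$ is generated by the images of $a,b,c,d$ and by the unbracketed entries in the rows $p,r,q$. All of these lie in $\Lambda$, and they include its seven generators. (b) Read the column $\theta(\xi)$ in the last three rows. (c) The unbracketed entries of those rows lie in $\fa$ and include $q$, $bd$, $dr$. Leibniz' rule and (a) extend the inclusion from the generators to all of $\fa$. Q.E.D.

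\medskip

Part (a) is the counterexample of \cite{CDLL}.

\subsection{Building the varieties.}
Let $O$ be a polynomial ring in variables $x_i$, and write $\partial_i=\partial/\partial x_i$. Let $F$ be a finite extension of its fraction field.

\begin{defn}
A {\em Riccati module} is a finitely generated $O$-submodule $J\subset F$ which contains $1$, generates the field $F$, and satisfies $\partial_iJ\subset J^2$ for all $i$. Its {\em ring} $R_J$ is the subalgebra of $F(a,b,c,d)$ generated by $O$, $\Lambda$ and the products $\xi\psi$ with $\xi\in\fa$, $\psi\in J$. We put $X_J=\Spec R_J$.
\end{defn}

We extend $\theta$ to $F(a,b,c,d)$ by the identity on $F$. Subrings of this field will be prolonged in the coordinates $(a,b,c,d,x)$.

\begin{prop}\label{prop:loop}
$\theta(R_J^1)=R_J$. In particular $X_J$ is isomorphic to an open subset of $\Nn(X_J)$.
\end{prop}

\paragraph{\bf Proof.} The ring $\theta(R_J^1)$ is generated by $O$, by $\theta(\Lambda^1)=\Lambda$, and by the elements
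$$\theta(\xi)\,\psi,\qquad \theta(\xi)\,\partial_i\psi,\qquad \theta(\partial_e\xi)\,\psi \qquad (\xi\in\fa,\ \psi\in J).$$
Those of the first two kinds lie in $\fa^2J^2\subset R_J$, by Lemma \ref{lem:seed}(b). Those of the third kind lie in $\fa J$ and generate it over $\Lambda$, by Lemma \ref{lem:seed}(c). Q.E.D.

\medskip

The singularities of $X_J$ are seen after inverting three monomials. The monomials $a,b,c,p$ form a basis of the group of Laurent monomials, and
$$d=a\,(p/c),\qquad q=a\,(b^2/c),\qquad r=a\,(b^3/cp).$$
So inverting $bcp$ turns $\fa$ into the principal ideal $(a)$, and
\begin{equation}\label{eq:loc}
R_J[1/bcp]=O[aJ]\,[b^{\pm1},c^{\pm1},p^{\pm1}].
\end{equation}

\section{Language. Results.}

\begin{defn}
A {\em singularity} is the analytic germ $(Y,y)$ of a variety of positive dimension at a point. It {\em occurs} on $X$ if some germ of $X$ is analytically isomorphic to $(Y,y)\times(\C^m,0)$ for some $m\ge0$. A {\em Nash transform} of $X$ is a variety obtained from $X$ by finitely many Nash blow-ups and normalizations, in any order.
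\end{defn}

\subsection{Murphy's law.}

\begin{thm}\label{thm:nash}
Let $Y$ be an affine variety of dimension $n\ge1$. There is an affine variety $X$ of dimension $n+4$ such that
\begin{itemize}
\item[(a)] $Y\times(\C^*)^4$ is isomorphic to an open subset of $X$, and
\item[(b)] $X$ is isomorphic to an open subset of $\Nn(X)$.
\end{itemize}
Hence every singularity of $Y$ occurs on $\Nn^k(X)$ for every $k\ge0$.
\end{thm}

\paragraph{\bf Proof.} Choose a Noether normalization $O=\C[x_1,\ldots,x_n]\subset\Oo(Y)$. Clearing the denominators in the derivatives of finitely many generators, we find $0\ne g\in O$ with $g\,\partial_i\Oo(Y)\subset\Oo(Y)$ for all $i$. Put $J=g^{-1}\Oo(Y)$. For $\varphi\in\Oo(Y)$ we have
$$\partial_i(\varphi/g)=(g\,\partial_i\varphi-\varphi\,\partial_ig)/g^2\in J^2 ,$$
so $J$ is a Riccati module. Take $X=X_J$. Proposition \ref{prop:loop} gives (b). Inverting $t=a/g$ in $O[aJ]$ gives $\Oo(Y)[t^{\pm1}]$, so (\ref{eq:loc}) gives (a). The last assertion follows by induction on $k$, since $\Nn$ preserves open inclusions. Q.E.D.

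\medskip

{\bf Example.} For the cusp $y^2=x^3$ take $g=x$. Then $R_J$ is obtained from $\Lambda[x]$ by adjoining $\fa/x$ and $\fa\,y/x$. Every level of the tower of this fivefold is transversally a cusp along a divisor. This does not conflict with Nobile's theorem. Each copy of the cusp is resolved one level up, and that level contains a fresh copy. The same can be done, in dimension five, for each curve in Arnol'd's list \cite{Arn}.

\medskip

The variety just constructed is of no use for the normalized tower. Its normalization contains $\Oo(Y)$ as a subring, and the next prolongation differentiates that subring. We will need a different Riccati module, and control of the integral closure.

\begin{thm}\label{thm:normal}
Let $(Y,y)$ be a normal singularity of dimension $n$. There is a normal affine variety $X$ of dimension $n+5$, isomorphic to an open subset of $\nN(X)$, such that $(Y,y)$ occurs on every Nash transform of $X$.
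\end{thm}

\begin{cor}
Let $\mathcal C$ be a class of singularities which contains a germ whenever it contains the product of that germ with $\C$. If every variety has a Nash transform with all its germs in $\mathcal C$, then $\mathcal C$ contains every normal singularity.
\end{cor}

This is immediate from the theorem. It rules out the rational singularities, and with them the toroidal and the quotient singularities. It also rules out the Cohen--Macaulay ones. For instance, the cone over a smooth plane cubic yields a normal variety of dimension $7$, no Nash transform of which has rational singularities.

\subsection{Towers which make matters worse.}
In Theorem \ref{thm:normal} the bad singularity is present from the start. It need not be.

\begin{thm}\label{thm:double}
Let $(Y,y)$ be a normal singularity. There is a hypersurface
$$Z=\{uv=f(x_0,\ldots,x_m)\},\qquad f \text{ monic in } x_0,$$
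such that $(Y,y)$ occurs on $\nN{}^k(Z)$ for every $k\ge1$.
\end{thm}

Such a $Z$ is a flat family, over $\C^m$, of surfaces with only $A_\ell$ singularities. By Elkik's theorem \cite{Elk} its own singularities are rational.

\medskip

A toric tower could fail to end in two ways: by entering a cycle, or by running through infinitely many different singularities (see \cite{ALPPT} and \cite[\S2]{CDLLc}). The examples of \cite{CDLL, CDLL3, CDLLc, LPR} exhibit the first. The second also happens.

\begin{thm}\label{thm:growth}
There are normal affine toric varieties $T_1$ and $T_2$, of dimensions $5$ and $9$, such that for every $k\ge0$:
\begin{itemize}
\item[(a)] a cyclic quotient surface singularity with group of order at least $10\,(13/12)^k$ occurs on $\nN{}^k(T_1)$;
\item[(b)] $\nN{}^k(T_2)$ has a point of multiplicity at least $10\,(13/12)^k$.
\end{itemize}
\end{thm}

Theorems \ref{thm:normal} and \ref{thm:double} are proved in Section 4, and Theorem \ref{thm:growth} in Section 5.

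\section{Tools and proofs.}

We first describe the normalization of $R_J$. Its elements will be sums of products of a monomial, of some order along $\fa$, with a function whose poles are bounded by that order. We treat the two factors in turn.

\subsection{The order of a monomial.}
A {\em weight} is a homomorphism $w$ from the group of Laurent monomials to $\R$ which is non-negative on $S$. Put $w(\fa)=\min\{w(q),w(bd),w(dr)\}$, and let $\Pi$ be the polyhedron of weights with $w(\fa)\ge1$. The {\em order} of $\xi\in S$ is
$$\kappa(\xi)=\min_{w\in\Pi}w(\xi).$$
By rescaling, every weight satisfies
\begin{equation}\label{eq:order}
w(\xi)\ge\kappa(\xi)\,w(\fa).
\end{equation}

\begin{lem}\label{lem:half}
For $\xi\in S$ the number $2\kappa(\xi)$ is an integer, and $\kappa(\xi)\ge1$ if and only if $\xi\in\fa$.
\end{lem}

\paragraph{\bf Proof.} The monomials $a,b,q,r$ also form a basis, since $c=ab^2/q$ and $d=q^2/br$. Let $\alpha,\beta,\gamma,\rho$ be their weights. Then $\Pi$ is given by $\alpha\ge\max(0,\gamma-2\beta)$ together with
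$$\gamma\ge1,\quad \beta\ge0,\quad \rho\ge0,\quad \beta\le2\gamma-1,\quad \beta+\rho\le2\gamma,\quad \rho\le\beta+\gamma,\quad \rho\le2\gamma-1 .$$
The minimum defining $\kappa$ is attained at a vertex, so we show that the vertices are half-integral. At a vertex, $\alpha=\max(0,\gamma-2\beta)$.

If $\gamma=2\beta$, then $(\beta,\rho)$ is a vertex of the region $\beta\ge\frac12$, $0\le\rho\le\min(3\beta,4\beta-1)$. So it is $(\frac12,0)$, $(\frac12,1)$ or $(1,3)$. Otherwise $(\beta,\gamma,\rho)$ is a vertex of the polyhedron cut out by the seven displayed inequalities. Its face $\gamma=1$ is the square $0\le\beta,\rho\le1$, which has integral vertices. If $\gamma>1$, and one of $\beta=0$, $\rho=0$, $\beta=2\gamma-1$ holds, then at most two of the seven are equalities. So a vertex with $\gamma>1$ has equality in the last three, and is $(1,2,3)$. This proves the first assertion.

Clearly $\kappa\ge1$ on $\fa$. For the converse we use four points of $\Pi$:
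$$
\begin{array}{c|ccccccc}
 & a&b&c&d&p&q&r\\ \hline
w_1&0&1&0&0&0&2&3\\
w_2&1&0&0&1&0&1&1\\
w_3&1&0&0&2&1&1&0\\
w_4&0&1/2&0&3/2&3/2&1&0
\end{array}
$$
Suppose that $\kappa(\xi)\ge1$ and $\xi\notin\fa$. Write $\xi$ as a product of the seven generators. There is no factor $q$. Since $w_1(\xi)\ge1$ there is a factor $b$ or $r$, so there is no factor $d$. If there is a factor $p$, then by (\ref{eq:rel}) there is no factor $r$ or $a$, and so $w_2(\xi)=0$. This is impossible, so $\xi$ is a product of $a,b,c,r$. Now $w_3(\xi)\ge1$ requires a factor $a$, and $w_4(\xi)\ge1$ requires two factors $b$. But $ab^2=cq\in\fa$, a contradiction. Q.E.D.

\begin{lem}\label{lem:order}
Let $\xi\in\fa$ be a monomial, of order $\kappa$. Then $\kappa(\theta(\xi))\ge\kappa+1$. If $e$ is one of $a,b,c,d$ and $\partial_e\xi\ne0$, then $\theta(\xi/e)$ lies in $S$ and has order at least $\kappa$.
\end{lem}

\paragraph{\bf Proof.} Fix $w\in\Pi$. Then $w'=w\circ\theta$ is a weight, and $W=w'(\fa)$ is at least $2$ by Lemma \ref{lem:seed}(b). By (\ref{eq:order}) we have $w'(\xi)\ge\kappa W\ge\kappa+1$. This is the first assertion.

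By Lemma \ref{lem:seed}(c), $\theta(\xi/e)\in\fa$. This settles the case $\kappa=1$. By Lemma \ref{lem:half} we may now assume $\kappa\ge3/2$. We claim that
\begin{equation}\label{eq:three}
3\,w'(\eta)\ge2\,w'(e)+3\qquad\text{for } \eta=q,\ bd,\ dr .
\end{equation}
Table \ref{tab} shows that $\theta(\eta/e)\in\fa$, whence $w'(\eta)\ge w'(e)+1$ and (\ref{eq:three}) holds, unless $(\eta,e)=(q,d)$. In that case (\ref{eq:three}) follows from the identity $\theta(q)^3=a^2c\,q^3\,\theta(d)^2$. Thus $w'(e)\le\frac32(W-1)$, and
$$w'(\xi/e)\ \ge\ \kappa W-\tfrac32(W-1)\ =\ \kappa+(\kappa-\tfrac32)(W-1)\ \ge\ \kappa .$$
Q.E.D.

\subsection{Functions with bounded poles.}
From now on $F$ is the fraction field of $O$, and $J\subset F$ is a Riccati module. Consider the real-valued valuations $\nu$ of $F$ which are non-negative on $O$, the trivial one included. Put $\mu(\nu)=-\min\nu(J)\ge0$. For $\kappa\ge0$ let
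$$P_\kappa=\{\psi\in F:\ \nu(\psi)\ge-\kappa\,\mu(\nu)\ \text{ for all such }\nu\}.$$
These modules increase with $\kappa$. Recall that the normalization of a finitely generated domain is the intersection of the discrete valuation rings of its fraction field which contain it.

\begin{lem}\label{lem:closure}
$\overline{R_J}=\bigoplus_{\xi\in S}\ \xi\,P_{\kappa(\xi)}$.
\end{lem}

\paragraph{\bf Proof.} The ring $F\otimes\Lambda$ is normal and contains $R_J$. The torus acts on both rings. Hence $\overline{R_J}$ is spanned by elements $\xi\psi$ with $\xi\in S$ and $\psi\in F$.

Suppose that $\xi\psi\in\overline{R_J}$. Given $\nu$ and $w\in\Pi$, the formula
$$\textstyle\sum_\eta\eta\,\psi_\eta\ \mapsto\ \min_\eta\big(\mu(\nu)\,w(\eta)+\nu(\psi_\eta)\big)$$
defines a valuation which is non-negative on $R_J$. So $\nu(\psi)\ge-\mu(\nu)\,w(\xi)$. Minimizing over $w$ gives $\psi\in P_{\kappa(\xi)}$.

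Conversely, let $\psi\in P_{\kappa(\xi)}$. A discrete valuation which is non-negative on $R_J$ restricts to a valuation $\nu$ of $F$ and to a weight $w$. Being non-negative on $\fa J$, it satisfies $w(\fa)\ge\mu(\nu)$. By (\ref{eq:order}) its value on $\xi\psi$ is non-negative. Q.E.D.

\medskip

The next lemma is an algebraic Cauchy estimate. It rests on Seidenberg's theorem \cite{Sei}: a derivation of a finitely generated domain over $\C$ maps the normalization into itself.

\begin{lem}\label{lem:cauchy}
If $2\kappa$ is a non-negative integer, then $\partial_iP_\kappa\subset P_{\kappa+1}$.
\end{lem}

\paragraph{\bf Proof.} Fix $\psi\in P_\kappa$ and a valuation $\nu$. Choose $\tau$ with $1/\tau\in J$ and $\nu(\tau)=\mu(\nu)$. Let $\sigma$ be a square root of $\tau$, and put $B=O[\tau J,\sigma]$. We have
$$\partial_i\tau=-\tau^2\,\partial_i(1/\tau)\in(\tau J)^2\subset B .$$
The derivation $D=\tau\partial_i$ preserves $B$. Indeed $D(O)\subset B$, $D\sigma=\frac12\sigma\,\partial_i\tau$, and $D(\tau\varphi)=\tau\varphi\,\partial_i\tau+\tau^2\partial_i\varphi\in B$ for $\varphi\in J$. So $D$ preserves $\overline B$.

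A discrete valuation which is non-negative on $B$ restricts to a valuation $\nu'$ of $F$ with $\mu(\nu')=\nu'(\tau)$. Hence $\sigma^{2\kappa}\psi\in\overline B$, and so
$$\sigma^{2\kappa+2}\,\partial_i\psi=D(\sigma^{2\kappa}\psi)-\kappa\,\sigma^{2\kappa}\psi\,\partial_i\tau\ \in\ \overline B .$$
Any extension of $\nu$ to $F(\sigma)$ is non-negative on $B$, and therefore on $\overline B$. This gives $\nu(\partial_i\psi)\ge-(\kappa+1)\mu(\nu)$. Q.E.D.

\subsection{The cycle survives normalization.}
Let $f_0,\ldots,f_m\in O$ be nonzero polynomials, and put
\begin{equation}\label{eq:J}
J=O+Of_0^{-1}+\cdots+Of_m^{-1}.
\end{equation}
This is a Riccati module, since $\partial_i(1/f_j)=-\partial_if_j/f_j^2$.

\begin{prop}\label{prop:key}
Suppose that each $f_j$ is squarefree. If $R$ is a ring with $R_J\subset R\subset\overline{R_J}$, then $R_J\subset\theta(R^1)\subset\overline{R_J}$.
\end{prop}

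\paragraph{\bf Proof.} The first inclusion follows from Proposition \ref{prop:loop}. That proposition also gives $\theta(R_J)\subset R_J$, so $\theta(\overline{R_J})\subset\overline{R_J}$. It remains to show that $\theta$ takes each first derivative of an element $\xi\psi$ as in Lemma \ref{lem:closure} into $\overline{R_J}$. Write $\kappa=\kappa(\xi)$.

Suppose that $\kappa<1$. Let $\nu$ be the order of vanishing along an irreducible polynomial. Then $\mu(\nu)\le1$, because the $f_j$ are squarefree, and so $\nu(\psi)>-1$. Thus $\psi$ has no poles, $\xi\psi\in R_J$, and Proposition \ref{prop:loop} applies.

Suppose that $\kappa\ge1$, so that $\xi\in\fa$. The images of the derivatives are
$$\theta(\xi)\,\partial_i\psi\qquad\text{and}\qquad\theta(\partial_e\xi)\,\psi .$$
In the first, $\theta(\xi)$ has order at least $\kappa+1$ by Lemma \ref{lem:order}, and $\partial_i\psi\in P_{\kappa+1}$ by Lemmas \ref{lem:half} and \ref{lem:cauchy}. In the second, $\theta(\partial_e\xi)$ is zero or a multiple of a monomial of order at least $\kappa$, and $\psi\in P_\kappa$. Both lie in $\overline{R_J}$ by Lemma \ref{lem:closure}. Q.E.D.

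\subsection{Preparing singularities.}
We need a special case of Tougeron's implicit function theorem \cite{Tou}.

\begin{lem}\label{lem:tougeron}
Let $f$ be a polynomial in $x=(x_0,\ldots,x_n)$, and let $\delta=\partial_0f$. Near any point $(x,t)$ with $t=0$ there is a holomorphic map $x'(x,t)$, with $x'(x,0)=x$, such that
$$f(x')=f(x)-\delta(x)^2\,t,\qquad (\partial_if)(x')=(\partial_if)(x)+\delta(x)\,G_i(x,t).$$
Here the $G_i$ are holomorphic and vanish for $t=0$.
\end{lem}

\paragraph{\bf Proof.} Put $x'=(x_0+\delta(x)\zeta,\ x_1,\ldots,x_n)$. By Taylor's formula,
$$f(x')=f(x)+\delta(x)^2\big(\zeta+\zeta^2Q(x,\zeta)\big)$$
with $Q$ a polynomial. The ordinary implicit function theorem solves $\zeta+\zeta^2Q=-t$, with $\zeta(x,0)=0$. The second formula holds because $x'-x$ is divisible by $\delta(x)\zeta$. Q.E.D.

\begin{lem}\label{lem:prepare}
Let $(Y,y)$ be a normal singularity of dimension $n$. There are nonzero squarefree polynomials $f_0,\ldots,f_m$ in $O=\C[x_0,\ldots,x_n]$ such that $(Y,y)\times(\C,0)$ is a germ of
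$$V=\Spec O[\,f_j/f_l : 0\le j,l\le m\,].$$
\end{lem}

\paragraph{\bf Proof.} We may take $Y$ affine and normal. A Noether normalization and a primitive element give a finite birational map $\pi$ from $Y$ onto a hypersurface $H=\{f=0\}\subset\C^{n+1}$, with $f$ irreducible and monic in $x_0$. Then $\delta=\partial_0f$ is prime to $f$. So the ring $A=O[f/\delta^2]$ is the coordinate ring of the hypersurface $f(x)=\delta(x)^2t$. By Lemma \ref{lem:tougeron}, the map $(x,t)\mapsto(x',t)$ identifies this hypersurface with $H\times\C$ near $(\pi(y),0)$. Hence $\Spec\overline A$ has the germ $(Y,y)\times(\C,0)$ at some point $z$.

Write $\overline A=O[g_1/g_0,\ldots,g_m/g_0]$, where the polynomials $g_0,\ldots,g_m$ have no common factor. Let $\Gamma\subset\C^{n+1}\times\mathbb P^m$ be the closure of the graph of $[g_0:\cdots:g_m]$. Then $\Spec\overline A$ is an open subset of $\Gamma$. Take $m+1$ general linear forms on $\mathbb P^m$. They are independent, and none vanishes at $z$. Let $f_0,\ldots,f_m$ be the corresponding combinations of the $g_j$. By Bertini's theorem each $f_j$ defines a smooth hypersurface off the common zeros of the $g_j$. These zeros have codimension at least two, so $f_j$ is squarefree. Finally, $V$ is the open subset of $\Gamma$ on which none of the forms vanishes, and it contains $z$. Q.E.D.

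\subsection{Proof of Theorem \ref{thm:normal}.}
Take the $f_j$ of Lemma \ref{lem:prepare}, and define $J$ by (\ref{eq:J}). Inverting all the elements $a/f_j$ in $O[aJ]$ gives $\Oo(V)[t^{\pm1}]$, where $t=a/f_0$. By (\ref{eq:loc}), $V\times(\C^*)^4$ is open in $X_J$. So $(Y,y)$ occurs on $X_J$, necessarily at a normal point.

Put $X=\Spec\overline{R_J}$. Its dimension is $n+5$. We claim that every Nash transform of $X$ has an open subset isomorphic to $\Spec R$, for some ring $R$ between $R_J$ and $\overline{R_J}$. This holds for $X$. It is preserved by normalization, which replaces $R$ by $\overline{R_J}$. It is preserved by Nash blow-up, which replaces $R$ by $\theta(R^1)$, according to Lemma \ref{lem:chart} and Proposition \ref{prop:key}.

The map $\Spec R\to X_J$ is finite and birational, and so is an isomorphism over the normal points. Hence $(Y,y)$ occurs on every Nash transform of $X$. One blow-up followed by one normalization returns $R=\overline{R_J}$, so $X$ is isomorphic to an open subset of $\nN(X)$. Q.E.D.

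\subsection{Proof of Theorem \ref{thm:double}.}
Let $X$ be as in Theorem \ref{thm:normal}, and let $m=\dim X$. It suffices to find $Z$ such that every germ of $X$, multiplied by $(\C^2,0)$, is a germ of $\nN(Z)$. For then every germ of $\nN{}^{k-1}(X)$ occurs on $\nN{}^k(Z)$.

Choose a Noether normalization $\C[x_1,\ldots,x_m]\subset\Oo(X)$ and a primitive element $\varphi\in\Oo(X)$. Choose a nonzero polynomial $g(x_1,\ldots,x_m)$ such that all the $g\,\partial_i\varphi$ lie in $\Oo(X)$. Then $x_0=g\varphi$ is a primitive element whose derivatives lie in $\Oo(X)$. Let $f(x_0,\ldots,x_m)$ be its minimal polynomial, and put $\delta=\partial_0f$. In what follows $\partial_if$ is the partial derivative of this polynomial.

Prolong the hypersurface $\{f=0\}$ in the coordinates $x_1,\ldots,x_m$. Up to the signs of the new coordinates $\eta_1,\ldots,\eta_m$, we obtain the closure $H^1$ of the set
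$$\{(x,\eta):\ f(x)=0,\quad \delta(x)\ne0,\quad \eta_i=\partial_if/\delta\}.$$
Its coordinate ring lies between $\C[x_0,\ldots,x_m]/(f)$ and $\Oo(X)$, so its normalization is $X$.

Now prolong $Z=\{uv=f(x)\}$ in the coordinates $u,v,x_1,\ldots,x_m$. The derivatives of $x_0$ are $v'=v/\delta$, $u'=u/\delta$ and $-\partial_if/\delta$. So we obtain the closure $Z^1$ of the set
$$\{(x,\eta,u',v'):\ f(x)=\delta(x)^2u'v',\quad \delta(x)\ne0,\quad \eta_i=\partial_if/\delta\}.$$
Apply Lemma \ref{lem:tougeron} with $t=u'v'$. The map
$$(x,\ \eta_i,\ u',\ v')\ \mapsto\ \Big(x',\ \frac{\eta_i+G_i}{1+G_0},\ u',\ v'\Big)$$
is the identity on $u'=v'=0$ and preserves $u'$ and $v'$. So it is a local biholomorphism near each point of that subspace. Since $\delta(x')=\delta(x)(1+G_0)$, it locally identifies the second set with the product of the first set and $\C^2$. It therefore identifies $Z^1$ with $H^1\times\C^2$ near each point of $H^1\times\{0\}$. Normalizing, and using Lemma \ref{lem:chart}, we get the required germs of $\nN(Z)$. Q.E.D.

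\section{Towers which never repeat.}

The ideal $\fa$ is reproduced exactly. We now replace it by a monomial which is so deep that $\theta$ more than doubles it.

\subsection{Depth.}
In this subsection we write monomials additively, as points of the lattice $\Z^4$. Let $C\subset\R^4$ be the cone spanned by $S$. Its lattice points are the elements of $S$, and $\theta(C)\subset C$. Put $h_0=3a+6q+r$. By Table \ref{tab},
$$\theta(h_0)-\tfrac{13}{6}h_0=\tfrac12a+b+\tfrac56r\in C .$$
Moreover $h_0-\theta(e)\in C$ for $e=a,b,c,d$, since $\theta(e)$ is $r$, $a+q$, $a+r$ or $2q-b$.

The {\em depth} $o(h)$ of $h\in C$ is the largest $\tau$ with $h-\tau h_0\in C$. It is homogeneous and concave. The weight $w_2$ of Lemma \ref{lem:half} has $w_2(h_0)=10$. So, for $h\in S$ and any $e$ with $\partial_eh\ne0$,
\begin{equation}\label{eq:depth}
o(\theta h)\ge\tfrac{13}{6}\,o(h),\qquad o(\theta(h-e))\ge\tfrac{13}{6}\,o(h)-1,\qquad w_2(h)\ge10\,o(h).
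\end{equation}
Here $\theta(h-e)\in S$ by Lemma \ref{lem:seed}(a).

Let $\ell=1$ or $2$, and let $\Lambda_\ell$ be the tensor product of $\ell$ copies of $\Lambda$. Let $\theta$ act on each copy. Extend $o$ and $w_2$ by adding over the copies, so that (\ref{eq:depth}) remains valid. Adjoin a variable $s$, fixed by $\theta$, and use it as a further coordinate. For rational $t\ge1$ let $E_t$ be the ring spanned by the monomials
$$\chi^hs^{-j},\qquad h\in S^\ell,\quad j\in\Z,\quad o(h)\ge tj ,$$
where $\chi^h$ is the monomial with exponent $h$. These exponents are the lattice points of a rational polyhedral cone, so $E_t$ is normal.

\begin{lem}\label{lem:deep}
$\theta(E_t^1)\subset E_{t'}$, where $t'=13t/12$.
\end{lem}

\paragraph{\bf Proof.} If $j\le0$, then $\theta$ takes the monomial and its derivatives into $\Lambda_\ell[s]$. If $j\ge1$, then (\ref{eq:depth}) gives $o(\theta h)\ge2t'j\ge t'(j+1)$. This accounts for the monomial and for its $s$-derivative. The other derivatives are covered by $o(\theta(h-e))\ge2t'j-1\ge t'j$. Q.E.D.

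\subsection{Proof of Theorem \ref{thm:growth}.}
Let $D_0$ be the normalization of the ring obtained from $\Lambda_\ell[s]$ by adjoining $\chi^{h_0}/s$, once for each copy of $\Lambda$. Put $T_\ell=\Spec D_0$. Let $D_{k+1}$ be the normalization of $\theta(D_k^1)$. Then $D_k$ is a normal monomial algebra, and $\Spec D_k$ is isomorphic to an open subset of $\nN{}^k(T_\ell)$. By induction and Lemma \ref{lem:deep},
$$\Lambda_\ell[s]\subset D_k\subset E_{t_k},\qquad t_k=(13/12)^k .$$
Also $D_k$ contains $\theta^k(\chi^{h_0})/s$ for each copy.

Invert $b,c,p$ in each copy. The result is a Laurent polynomial ring over a normal monomial algebra $D'$, with
$$\C[a_1,\ldots,a_\ell,s]\subset D'\subset\C[a_1,\ldots,a_\ell,s^{\pm1}].$$
In the basis $a,b,c,p$ the exponent of $a$ is $w_2$. Hence (\ref{eq:depth}) gives
\begin{equation}\label{eq:far}
a^\alpha s^{-j}\in D'\quad\Longrightarrow\quad|\alpha|\ge10\,t_k\,j .
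\end{equation}
Moreover $D'$ contains $a_i^N/s$ for each $i$ and large $N$.

(a) Let $\ell=1$. The cone of exponents of $D'$ is spanned by $(0,1)$ and by a primitive vector $(N,-j)$ with $j\ge1$. So $\Spec D'$ is a cyclic quotient singularity whose group has order $N$. By (\ref{eq:far}), $N\ge10\,t_k$.

(b) Let $\ell=2$. The polynomials $\varphi(a_1,a_2)$ with $\varphi/s\in D'$ form an integrally closed monomial ideal $\mathfrak c$ of finite colength. Let $N\ge10\,t_k$ be the least degree of its monomials, attained at $a_1^{n_1}a_2^{n_2}$. By convexity of the Newton polygon, $\mathfrak c$ has a minimal generator with $a_1$-exponent $i$ for each $i\le n_1$, and one with $a_2$-exponent $i$ for each $i\le n_2$. This makes $N+1$ distinct minimal generators $a^\alpha$.

No such $a^\alpha/s$ is a product of two non-constant monomials of $D'$. For one factor would be $a^\beta/s^j$ with $j\ge1$. Then $a^\beta\in\mathfrak c$, so $\beta=\alpha$ by minimality, and hence $j\ge2$. Normality of $D'$ would then put $a^{\lceil\alpha/2\rceil}/s$ in $D'$. This contradicts minimality, because $|\alpha|\ge10$. By (\ref{eq:far}), $s$ is not such a product either.

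So $\Spec D'$ has embedding dimension at least $N+2$ at its fixed point. It has dimension $3$, and it is Cohen--Macaulay by Hochster's theorem \cite{Hoc}. The multiplicity of a Cohen--Macaulay local ring exceeds the difference between its embedding dimension and its dimension \cite{Abh}. Thus the multiplicity is at least $N$. Q.E.D.

\section{Open Problems.}

\subsection*{On low dimensions.}
\paragraph{Q1.} Does the normalized tower resolve every threefold? The computations of \cite{ALPPT, CDLLc} suggest that it does so for toric threefolds.

\medskip

\paragraph{Q2.} What is the least dimension of a variety whose normalized tower has a non-rational singularity at every level? By \cite{Hir} and Theorem \ref{thm:normal} it lies between $3$ and $7$.

\subsection*{On universality.}
\paragraph{Q3.} Can the variety $X$ of Theorem \ref{thm:normal} be taken to have an isolated singularity, if we ask only that $(Y,y)$ occur on $\nN{}^k(X)$ for all $k\ge1$?

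\medskip

\paragraph{Q4.} Is there a single variety in whose tower every curve singularity defined over $\overline{\mathbb Q}$ occurs? The varieties of Theorem \ref{thm:nash} depend on the singularity, while Theorem \ref{thm:growth} shows that one tower can hold infinitely many.

\medskip

\paragraph{Q5.} Does Murphy's law hold for the towers formed from Yasuda's higher Nash blow-ups \cite{Yas}?

\end{document}
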